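\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bCP}{\overline{\mathbb{CP}}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\kod}{Kod}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{conj}{Conjecture}

\begin{document}
\sloppy
\title{Negative Kodaira Dimension and the Yamabe Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
LeBrun proved that a compact complex surface $M$ with even first Betti number has positive Yamabe invariant $Y(M)$ exactly when its Kodaira dimension is $-\infty$. We replace positivity by the optimal bound $Y(M)\geq Y(\CP_2)=12\sqrt2\pi$. Equality holds for the one-point blow-up of every geometrically ruled surface of positive genus. The geometrically ruled surfaces themselves, among them $S^2\times S^2$, have $Y\geq 8\sqrt5\pi$, so blowing up changes the invariant. The hypothesis on $b_1$ cannot be removed: a Hopf surface has $Y=8\sqrt6\pi/\sqrt{|\Gamma|}$, where $\Gamma$ is the torsion subgroup of its fundamental group.
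\end{abstract}

\section{Introduction}

The Yamabe invariant $Y(M)$ of a closed manifold is obtained by minimizing the normalized total scalar curvature in each conformal class and then taking the supremum over all classes. In dimension four it is at most $Y(S^4)=8\sqrt6\pi$.

For a compact complex surface with $b_1$ even, LeBrun \cite{lky} proved that $Y(M)$ is positive, zero or negative according as $\kod(M)$ is $-\infty$, belongs to $\{0,1\}$, or equals $2$. In the last two cases he also found its value. Albanese and LeBrun \cite{al} extended this to all surfaces outside class VII, while Albanese \cite{alb} showed that Inoue surfaces and their blow-ups have $Y=0$. The sign for the remaining surfaces is governed by the global spherical shell conjecture, a proof of which was recently announced \cite{gss}.

Much less is known about the size of $Y(M)$ when it is positive. Among surfaces with $b_1$ even, the only positive value computed so far is $Y(\CP_2)=12\sqrt2\pi$ \cite{lcp,gl}. It was left open in \cite{lky} whether blowing up preserves $Y$ when $\kod=-\infty$. More recently LeBrun \cite{lsigma} asked whether every rational surface satisfies $Y(M)\geq Y(\CP_2)$. The difficult case is $S^2\times S^2$, where the best previous bound was a little more than $16\pi$ \cite{bwz,lsigma}. Our main result answers this for rational and irrational surfaces alike.

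\begin{main}\label{A}
Let $M$ be the underlying $4$-manifold of a compact complex surface with $b_1(M)$ even. Then
\[
\begin{array}{lcl}
Y(M)\geq 12\sqrt2\pi&\Longleftrightarrow&\kod(M)=-\infty,\\
Y(M)=0&\Longleftrightarrow&\kod(M)=0\text{ or }1,\\
Y(M)<0&\Longleftrightarrow&\kod(M)=2.
\end{array}
\]
The constant $12\sqrt2\pi$ is optimal, and is attained by infinitely many diffeomorphism types.
\end{main}

A {\em geometrically ruled surface} is a holomorphic $\CP_1$-bundle over a compact curve. Apart from $\CP_2$, every surface with $b_1$ even and $\kod=-\infty$ is obtained from one of these by blowing up \cite{bpv}. Theorem \ref{A} is therefore a consequence of \cite{lky} and the following more precise statement.

\begin{main}\label{B}
Let $M$ be obtained by blowing up $k\geq0$ times a geometrically ruled surface over a curve of genus $q$.
\begin{enumerate}
\item[(i)] If $k=0$, then $Y(M)\geq8\sqrt5\pi$. Moreover, $Y(M)\to8\sqrt6\pi$ as $q\to\infty$.
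\item[(ii)] If $k=1$ and $q\geq1$, then $Y(M)=12\sqrt2\pi$.
\item[(iii)] For every $k\geq1$,
\[
12\sqrt2\pi\leq Y(M)\leq
\begin{cases}
4\pi\sqrt{2k+16}&\text{if }q\geq1,\\
4\pi\sqrt{2k+33/2}&\text{if }q=0.
\end{cases}
\]
\end{enumerate}
\end{main}

Thus $Y$ is non-constant on {\em every} birational class of Kodaira dimension $-\infty$ with $b_1$ even. It is not even monotone under blowing up, since
\[
Y(\CP_2)<53.4,\qquad Y(\CP_2\#\bCP_2)>56.1,\qquad Y(\CP_2\#2\bCP_2)<54.1 .
\]

One would like to drop the hypothesis on $b_1$ and conclude that no complex surface has Yamabe invariant in the interval $(0,12\sqrt2\pi)$. This turns out to be false.

\begin{main}\label{C}
Let $\Gamma\subset SO(4)$ be a finite group acting freely on $S^3$, and let $M$ be the mapping torus of a finite-order isometry of $S^3/\Gamma$. Then
\[
Y(M)=\frac{8\sqrt6\pi}{\sqrt{|\Gamma|}}.
\]
In particular, this formula holds for every Hopf surface, with $\Gamma$ the torsion subgroup of $\pi_1(M)$.
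\end{main}

The case of trivial $\Gamma$ is classical \cite{kob}. Theorem \ref{C} is a four-dimensional counterpart of the recent computation of $Y(S^3/\Gamma)$ by Loren \cite{loren}; see also \cite{mwyz}.

These results stop short of computing $Y$ for every surface of Kodaira dimension $-\infty$. When $b_1$ is even and $M\neq\CP_2$, we obtain the exact value only in case (ii) of Theorem \ref{B}. The remaining cases are discussed in \S\ref{end}.

\section{Yamabe Constants}

This section fixes notation and proves two standard lemmas in the form we need. For a connected Riemannian $4$-manifold $(M,g)$ with scalar curvature $s$, not necessarily compact, put
\[
Q_g(u)=\int_M(6|du|^2+su^2)\,d\mu,\qquad
Y(M,g)=\inf_{u\neq0}\frac{Q_g(u)}{\|u\|_{4}^2},
\]
where $u$ is Lipschitz with compact support. Both $Q_g(u)$ and $\|u\|_4$ are unchanged when $(g,u)$ is replaced by $(v^2g,u/v)$. One always has $Y(M,g)\leq8\sqrt6\pi$, with equality for the standard metrics on $S^4$, $\R^4$ and $\R\times S^3$. If $M$ is closed, the infimum is attained by a smooth positive function \cite{lp}, and $Y(M)=\sup_gY(M,g)$. Our Laplacian is $\Delta=d^*d$.

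We will use Kobayashi's inequality \cite{kob}: if $Y(M_1),Y(M_2)\geq0$, then
\begin{equation}\label{sum}
Y(M_1\#M_2)\geq\min\{Y(M_1),Y(M_2)\}.
\end{equation}
The first lemma goes back to Aubin \cite{aubin}.

\begin{lem}\label{cover}
If $M'\to M$ is a finite Riemannian covering of closed $4$-manifolds and $Y(M,g)>0$, then $Y(M,g)\leq Y(M',g)$.
\end{lem}
\begin{proof}
Given a smooth $u>0$ on $M'$, define $v>0$ on $M$ by letting $v^2$ be the sum of $u^2$ over each fiber. The Schwarz inequality gives $Q(v)\leq Q(u)$, and clearly $\|v\|_4\geq\|u\|_4$. Hence $Q(u)\geq Y(M,g)\|u\|_4^2$.
\end{proof}

The second is a form of the blow-up argument used in \cite{afp,adh1}.

\begin{lem}\label{limit}
Let $P$ be a complete $4$-manifold of constant scalar curvature $s_0>0$. Let $(M_j,g_j)$ be closed $4$-manifolds which converge to $P$ in the pointed $C^\infty$ sense for every choice of base points. Then $\liminf Y(M_j,g_j)\geq Y(P,g_P)$.
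\end{lem}
\begin{proof}
The hypothesis implies that $s_{g_j}\to s_0$ uniformly, so $Y_j=Y(M_j,g_j)$ is eventually positive. Suppose that $Y_j\to Y_\infty<Y(P,g_P)$ along a subsequence. Choose minimizers $u_j>0$ with
\[
6\Delta u_j+s_{g_j}u_j=Y_ju_j^3,\qquad\|u_j\|_4=1,
\]
and take the base point to be a point where $u_j$ attains its maximum $m_j$. There $Y_jm_j^2\geq s_{g_j}$, so $m_j$ is bounded away from zero.

If the $m_j$ are bounded, elliptic estimates yield a subsequential limit $u\not\equiv0$ on $P$, which is square-integrable because $Q(u_j)=Y_j$ and $s_0>0$. Otherwise, rescale to $(m_j^2g_j,u_j/m_j)$ and obtain a limit $u\not\equiv0$ on flat $\R^4$. In either case $6\Delta u+su=Y_\infty u^3$ and $\|u\|_4\leq1$.

Let $\chi$ be a cut-off which is $1$ on the ball of radius $R$, vanishes outside the ball of radius $2R$, and has $|d\chi|\leq2/R$. Then
\[
Q(\chi u)=Y_\infty\int\chi^2u^4+6\int|d\chi|^2u^2 .
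\]
The last term tends to zero as $R\to\infty$. On $P$ this is because $u\in L^2$, and on $\R^4$ it follows from H\"older's inequality. The limit space thus has Yamabe constant at most $Y_\infty\|u\|_4^2\leq Y_\infty$. This contradicts $Y_\infty<Y(P,g_P)\leq 8\sqrt6\pi$.
\end{proof}

\section{Results from Index Theory}

Let $D$ be the Dirac operator of an oriented $4$-manifold, twisted by a unitary connection with curvature $F$. As usual, the spin bundles $S_\pm$ and the twisting bundle need only exist locally, provided their tensor products exist globally. On twisted sections of $S_\pm$ one has
\begin{equation}\label{weitz}
D^2=\nabla^*\nabla+\frac s4+\mathcal R^\pm,
\end{equation}
where $\mathcal R^\pm$ is Clifford multiplication by $F^\pm$. A real 2-form $\varphi\in\Lambda^\pm$ acts on $S_\pm$ with operator norm $\sqrt2|\varphi|$. All our upper bounds rest on the following argument of Gursky and LeBrun \cite{gl}.

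\begin{lem}\label{dirac}
Let $(M,g)$ be a closed $4$-manifold, and let $D$ be a twisted Dirac operator of positive index on a finite cover $\hat M$. If $h$ is a continuous function on $M$ whose lift dominates the pointwise operator norm $4|\mathcal R^+|$, then $Y(M,g)\leq\|h\|_{L^2(M)}$. For negative index the same holds with $\mathcal R^-$ in place of $\mathcal R^+$.
\end{lem}
\begin{proof}
If not, choose a smooth $h'>h$ with $\|h'\|_2<Y(M,g)$. By the Schwarz inequality, the operator $6\Delta+s-h'$ is positive. If $u>0$ is its lowest eigenfunction, the metric $u^2g$ has scalar curvature $u^{-3}(6\Delta+s)u>u^{-2}h$. This conformal change multiplies $|\mathcal R^\pm|$ by $u^{-2}$. So (\ref{weitz}), for the lifted metric $u^2g$, excludes harmonic spinors of the chirality required by the index.
\end{proof}

For a class $a\in H^2(X,\R)$, let $a^+$ be the self-dual part of its harmonic representative. Let $\tau$ denote the signature. If $c$ is an integral lift of $w_2(X)$ with $c^2>\tau(X)$, the estimate of \cite{gl} reads
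\begin{equation}\label{GL}
Y(X,g)\leq4\pi\sqrt{2(c^+)^2}.
\end{equation}
Its drawback is that $(c^+)^2$ depends on $g$ when the intersection form is indefinite. We remove this dependence by moving $c$ through a continuous family of real classes. The device, twisting by projectively flat bundles, is familiar from index theory on non-simply connected manifolds \cite{gromov}.

\begin{prop}\label{flat}
Let $X$ be a closed oriented $4$-manifold and $c$ an integral lift of $w_2(X)$. Let $f\in H^2(X,\Z)$ be the pull-back of the orientation class under a smooth map $\varpi:X\to\Sigma$ to a closed oriented surface of genus at least $1$. If $t\in\R$ and $a=c+tf$ satisfies $a^2>\tau(X)$, then every metric $g$ on $X$ has
\[
Y(X,g)\leq4\pi\sqrt{2(a^+)^2}.
\]
\end{prop}
\begin{proof}
By continuity in $t$, we may assume that $t=2d/m$ with $d,m\in\Z$ and $m>0$. Let $\alpha$ be an area form on $\Sigma$ of integral $1$. Since the genus is positive, there is a connected $m$-fold covering of $\Sigma$. It carries a line bundle of degree $d$ whose curvature is the pull-back of $-2\pi i(d/m)\alpha$. Push this down to $\Sigma$ and pull the result back to $X$. We get a Hermitian bundle $V$ of rank $m$ with curvature $-\pi it\,\varpi^*\alpha\otimes\mathrm{Id}$.

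Let $\varphi$ be the harmonic representative of $a$. Take a spin$^c$ structure whose determinant line $L$ has Chern class $c$, and give $L$ a connection with curvature $-2\pi i(\varphi-t\varpi^*\alpha)$. Then $L^{1/2}\otimes V$ has curvature $-\pi i\varphi\otimes\mathrm{Id}$. The corresponding Dirac operator has index $m(a^2-\tau(X))/8>0$, and $|\mathcal R^+|=\sqrt2\pi|\varphi^+|$. Now apply Lemma \ref{dirac}.
\end{proof}

\begin{thm}\label{upper}
The upper bounds in Theorem \ref{B}(iii) hold.
\end{thm}
\begin{proof}
Fix a metric $g$ on $M$. Since $b^+(M)=1$, the self-dual harmonic forms are spanned by one class $\omega$, which we normalize by $\omega^2=1$.

Suppose first that $q\geq1$. Let $f$ be the fiber class and $E_1,\dots,E_k$ the exceptional classes. For a suitable $\epsilon\in\{0,1\}$, the class
\[
c=3E_1+E_2+\dots+E_k+\epsilon f
\]
is a lift of $w_2(M)$. Since $f\neq0$, $f^2=0$, and $\omega^\perp$ is negative definite, we have $f\cdot\omega\neq0$. So there is a real $t$ for which $a=c+tf$ is orthogonal to $\omega$. Also $a^2=-(k+8)$, because $f\cdot E_j=0$. Now reverse the orientation. On $\overline M$ the class $a$ is self-dual, and $a^2=k+8>k=\tau(\overline M)$. Proposition \ref{flat} gives $Y(M,g)\leq4\pi\sqrt{2k+16}$.

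Now suppose that $q=0$. For $k\geq4$ the asserted bound exceeds $8\sqrt6\pi$, so assume $k\leq3$, and put $n=k+1$. Consider integral bases $H,E_1,\dots,E_n$ in which the intersection form is $\mathrm{diag}(1,-1,\dots,-1)$ and $\omega\cdot H>0$. Choose one which minimizes $\omega\cdot H$. This is possible because $2(\omega\cdot x)^2-x^2$ is a positive definite form. After reordering and changing signs, the numbers $a_j=\omega\cdot E_j$ satisfy $a_1\geq\dots\geq a_n\geq0$; set $a_j=0$ for $j>n$.

Reflect the basis in $H-E_1-E_2-E_3$, or in $H-E_1-E_2$ if $n=2$. Minimality then shows that
\[
p:=\omega\cdot(H-E_1)\geq a_2+a_3 .
\]
We also have $p>0$, and the equation $\omega^2=1$ reads
\begin{equation}\label{norm}
1=p^2+2pa_1-\sum_{j\geq2}a_j^2 .
\end{equation}
Since $n\leq4$, the last sum is at most $a_1(a_2+2a_3)\leq2pa_1$. Hence $p\leq1$.

If $p\geq\frac12$, take $c=3H-\sum E_j$, which has $c^2=9-n>\tau(M)$. Using (\ref{norm}), we find
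\[
0<c\cdot\omega=\frac1p+2p-\sum_{j\geq2}a_j\Bigl(1-\frac{a_j}p\Bigr)\leq\frac1p+2p\leq3,
\]
so (\ref{GL}) gives $Y(M,g)\leq12\sqrt2\pi$.

If $p<\frac12$, take $c=m(H-E_1)-3E_2-\sum_{j\geq3}E_j$, with $m$ an odd integer chosen so that $|c\cdot\omega|\leq p$. On $\overline M$ this lift of $w_2$ has $c^2=k+8>\tau(\overline M)$ and
\[
(c^+)^2=k+8+(c\cdot\omega)^2\leq k+8+\tfrac14 .
\]
Applying (\ref{GL}) to $\overline M$ finishes the proof.
\end{proof}

\section{The Projective Plane Revisited}

Our lower bounds come from an Einstein metric on $\CP_2$ with cone angle $4\pi/3$ along a line. It belongs to the family studied in \cite{ped,abreu,atl}. A Sobolev inequality for such singular spaces is proved in \cite{mond}, but here a short smoothing argument lets us use the classical theorem of Ilias \cite{ilias} instead: on a closed $4$-manifold with $\Ric\geq3$,
\begin{equation}\label{ilias}
\int(6|d\phi|^2+12\phi^2)\,d\mu\geq12\Vol^{1/2}\|\phi\|_4^2 .
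\end{equation}
The idea of dividing an Einstein metric by a circle action to get a weighted Sobolev inequality also appears in \cite[\S3]{lsigma}.

Let $g_{S^2}$ be the unit round metric, and give $Z=(0,\infty)\times S^2$ the metric $dr^2+g_{S^2}$.

\begin{prop}\label{weighted}
Every compactly supported Lipschitz function $U$ on $Z$ satisfies
\[
\int_Z\Bigl[6|dU|^2+\frac32\Bigl(1-\frac1{\sinh^2r}\Bigr)U^2\Bigr]
\geq\Bigl(\frac{160\pi}3\int_Z\frac{2+\cosh r}{\sinh r}\,U^4\Bigr)^{1/2}.
\]
\end{prop}
\begin{proof}
Let $\eta$ be the connection form of the Hopf fibration $S^3\to S^2$, normalized so that $d\eta$ is the area form of $g_{S^2}$. The fibers then have $\eta$-length $4\pi$. On $(0,\frac13)\times S^3$ consider
\[
G=\frac{dz^2}\Theta+\Phi\,g_{S^2}+\Theta\,\eta^2,\qquad
\Phi=z(1+3z),\qquad\Theta=\frac{z(1+z)(1-3z)}{1+3z}.
\]
Here $2\Phi\Phi''-\Phi'^2=-1$. For this $\Phi$ and any positive function $\Theta$, the standard formulas for such metrics give the Ricci eigenvalues
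\begin{equation}\label{ricci}
R_1=-\frac{(\Phi\Theta')'}{2\Phi}+\frac\Theta{2\Phi^2},\qquad
R_2=\frac{2-(\Theta\Phi')'}{2\Phi}-\frac\Theta{2\Phi^2}.
\end{equation}
The first belongs to the $z$ and fiber directions, and the second to the horizontal directions. Our $\Theta$ satisfies
\[
(\Phi\Theta)''=2-12\Phi,\qquad(\Theta\Phi')'+\Theta/\Phi=2-6\Phi,
\]
whence $R_1=R_2=3$. The volume is $16\pi^2\int_0^{1/3}\Phi\,dz=40\pi^2/27$. Since $\Phi/z$ and $\Theta/z$ are smooth and equal $1$ at $z=0$, the metric extends smoothly across a point there, with radial coordinate $2\sqrt z$. At the other end $\Theta'(\frac13)=-\frac23$, whereas smoothness would require slope $-1$.

To correct this, take $\varepsilon>0$ small and put $z_\varepsilon=\frac13-\frac\varepsilon{10}$. Choose a smooth convex function $\psi\geq0$ on $[0,z_\varepsilon]$ which vanishes for $z\leq\frac13-\varepsilon$ and satisfies
\[
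\psi(z_\varepsilon)=\Theta(z_\varepsilon)=\tfrac\varepsilon{15}+O(\varepsilon^2),\qquad
\psi'(z_\varepsilon)=1+\Theta'(z_\varepsilon)=\tfrac13+O(\varepsilon).
\]
Such a function exists because $0<\psi(z_\varepsilon)<\frac9{10}\varepsilon\psi'(z_\varepsilon)$. The function $\Theta-\psi$ is positive on $(0,z_\varepsilon)$ and vanishes at $z_\varepsilon$ with slope $-1$. Substituting it for $\Theta$ therefore defines a smooth metric on $\CP_2$. By (\ref{ricci}), the substitution changes $R_1$ and $R_2$ by
\[
\frac{\Phi^2\psi''+\Phi\Phi'\psi'-\psi}{2\Phi^2}\qquad\text{and}\qquad
\frac{(\psi\Phi')'}{2\Phi}+\frac\psi{2\Phi^2}.
\]
Both are non-negative, since $0\leq\psi\leq\varepsilon\psi'$ and $\Phi\Phi'=2$ at $z=\frac13$. So (\ref{ilias}) applies. Letting $\varepsilon\to0$, we conclude that functions with compact support in $(0,\frac13)\times S^3$ satisfy
\begin{equation}\label{cone}
Q_G(\phi)\geq\Bigl(\frac{640\pi^2}3\Bigr)^{1/2}\|\phi\|_4^2 .
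\end{equation}

Now substitute $z=1/(1+2\cosh r)$. Then $(dz/dr)^2=\Phi\Theta$, and $G=\Phi\,\hat G$, where
\[
\hat G=dr^2+g_{S^2}+W^2\eta^2,\qquad W=\frac{\sinh r}{2+\cosh r}.
\]
By conformal invariance, (\ref{cone}) also holds for $\hat G$, whose scalar curvature is $\hat s=2-2W''/W-W^2/2$. Apply it to $\phi=U/\sqrt W$, regarded as a function constant on the Hopf fibers. Integration by parts gives
\[
Q_{\hat G}(\phi)=4\pi\int_Z\Bigl[6|dU|^2+\Bigl(\hat s+6\frac{(\sqrt W)''}{\sqrt W}\Bigr)U^2\Bigr],\qquad
\|\phi\|_4^4=4\pi\int_Z\frac{U^4}W .
\]
Finally,
\[
\frac{W''}W=\frac{2-2\cosh r}{(2+\cosh r)^2},\qquad
\frac{W'^2}{W^2}=\frac1{\sinh^2r}+\frac3{(2+\cosh r)^2},
\]
so the coefficient of $U^2$ is
\[
2+\frac{W''}W-\frac{W^2}2-\frac32\frac{W'^2}{W^2}=\frac32\Bigl(1-\frac1{\sinh^2r}\Bigr).\qedhere
\]
\end{proof}

\section{Stretching Ruled Surfaces}

Let $H^2_c$ be the complete simply connected surface of curvature $-c^2$, so that $H_0^2=\R^2$. Write $Y_c$ for the Yamabe constant of the product $H^2_c\times S^2$, which has scalar curvature $2-2c^2$.

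We need two facts from Ammann, Dahl and Humbert \cite[\S\S2.4, 3.2]{adh2}, valid for $c\in[0,1]$. First, by symmetrization, $Y_c$ can be computed using only functions invariant under the rotations of $H^2_c$ about a point. Second,
\begin{equation}\label{nearone}
Y_c\geq8\sqrt6\pi\,c .
\end{equation}
This is useless at $c=0$, where the best previous estimate was $Y_0\geq0.68\cdot8\sqrt6\pi\approx41.9$, due to Petean and Ruiz \cite{pr}.

\begin{thm}\label{product}
For every $c\in[0,1]$ one has $Y_c\geq8\sqrt5\pi$.
\end{thm}
\begin{proof}
In polar coordinates $H^2_c$ has metric $dr^2+w^2d\theta^2$, where $w=\sinh(cr)/c$, or $w=r$ if $c=0$. Let $u$ be a rotation-invariant test function. The set $r=0$ has codimension two, so by a logarithmic cut-off we may assume that $u$ vanishes near it. Then $U=\sqrt w\,u$ has compact support in $Z$, and
\[
Q(u)=2\pi\int_Z(6|dU|^2+V_cU^2),\qquad\|u\|_4^4=2\pi\int_Z\frac{U^4}w,
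\]
where
\[
V_c=2-\frac{c^2}2-\frac3{2w^2}=2-\frac3{2r^2}\,\vartheta(cr),\qquad
\vartheta(x)=\frac{x^2}3+\frac{x^2}{\sinh^2x}.
\]
The derivative of $\vartheta$ has the sign of $\sinh^3x+3\sinh x-3x\cosh x$. This expression vanishes at $0$ and has derivative $3\sinh x\,(\sinh x\cosh x-x)\geq0$. So $\vartheta$ is increasing, and
\[
V_c\geq V_1=\frac32\Bigl(1-\frac1{\sinh^2r}\Bigr).
\]
Comparing Taylor coefficients shows that $3\sinh r\leq r(2+\cosh r)$, and hence
\[
\frac{2+\cosh r}{\sinh r}\geq\frac3r\geq\frac3w .
\]
Proposition \ref{weighted} now gives
\[
Q(u)\geq2\pi\Bigl(160\pi\int_Z\frac{U^4}w\Bigr)^{1/2}=8\sqrt5\pi\,\|u\|_4^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
A geometrically ruled surface $N\to\Sigma$ is an $S^2$-bundle with structure group $SO(3)$. Choose a connection and a metric $g_\Sigma$. Let $g_t$ be the associated submersion metric with unit round fibers and base $t^2g_\Sigma$. In coordinates on the base dilated by $t$, the connection form tends to zero in $C^\infty_{\rm loc}$ as $t\to\infty$. Thus $(N,g_t)$ converges to $\R^2\times S^2$ for every choice of base points. Lemma \ref{limit} and Theorem \ref{product} give $Y(N)\geq8\sqrt5\pi$.

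There are two oriented $S^2$-bundles over a surface of genus $q\geq1$, and both admit flat $SO(3)$-connections. For the non-trivial one, send the two generators of one handle to half-turns about perpendicular axes, and the other generators to the identity. There are also closed hyperbolic surfaces $\Sigma_q$, one in each genus $q\geq2$, whose systoles tend to infinity with $q$ \cite{liupetri}. Fix $c\in(0,1)$, rescale $\Sigma_q$ to have curvature $-c^2$, and use the flat connections. The resulting metrics converge to $H^2_c\times S^2$ for every choice of base points. Lemma \ref{limit} and (\ref{nearone}) give $\liminf_{q\to\infty}Y(N)\geq8\sqrt6\pi c$. Letting $c\to1$ proves (i).

For $k\geq1$, the manifold $M$ is diffeomorphic to $N\#k\bCP_2$. So (i) and (\ref{sum}) give
\[
Y(M)\geq\min\{8\sqrt5\pi,12\sqrt2\pi\}=12\sqrt2\pi .
\]
Together with Theorem \ref{upper}, this proves (iii). When $k=1$ and $q\geq1$ the two bounds coincide, which is (ii).
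\end{proof}

Theorem \ref{A} follows from Theorem \ref{B}, the equality $Y(\CP_2)=12\sqrt2\pi$, and the main theorem of \cite{lky}.

\section{Instantons and Hopf Surfaces}

The upper bound in Theorem \ref{C} comes from applying Lemma \ref{dirac} to a $\Gamma$-invariant instanton. Instantons on quotients of this kind were studied by Fintushel and Stern \cite{fs} and by Furuta \cite{furuta}. We find ours by a parity argument, in the spirit of the one Loren \cite{loren} uses for equivariant Einstein fillings.

Give $\mathfrak{su}(2)$ the norm $|\xi|^2=-\mathrm{tr}\,\xi^2$, so that an $SU(2)$-connection has
\[
8\pi^2c_2=\int(|F^-|^2-|F^+|^2)\,d\mu .
\]
Write $F^-=\sum_{a=1}^3\omega_a\otimes\xi_a$ in an orthonormal basis of $\Lambda^-$. Each $\omega_a$ acts with operator norm $\sqrt2$, and $\xi_a$ has operator norm $|\xi_a|/\sqrt2$. Hence
\begin{equation}\label{clifford}
|\mathcal R^-|\leq\sum|\xi_a|\leq\sqrt3\,|F^-| .
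\end{equation}

Let $E\to S^4$ be the $SU(2)$-bundle with $c_2=1$. We use the following standard facts \cite{ahs,dk}.
\begin{itemize}
\item Every connection on $E$ is irreducible. The space $\mathcal B$ of $L^2_3$ connections modulo gauge is a Hilbert manifold, and $A\mapsto F_A^+$ is a Fredholm section of a Hilbert bundle over it.
\item Consider anti-self-dual connections on $E$ for a convergent sequence of metrics. Either a subsequence converges in $\mathcal B$, or along a subsequence $|F|^2d\mu\to8\pi^2\delta_x$ for some point $x$.
\item For the round metric, the anti-self-dual moduli space is cut out transversely. It is equivariantly identified with hyperbolic $5$-space, on which the conformal group acts in the usual way. Its center is the standard instanton, for which $|F|$ is constant.
\end{itemize}

Let $\Gamma\subset SO(4)$ be non-trivial, finite, and act freely on $S^3$. It then acts on $S^4=(\R\times S^3)\cup\{p_-,p_+\}$, and fixes only the poles $p_\pm$.

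\begin{prop}\label{instanton}
Let $g$ be a $\Gamma$-invariant metric on $S^4$, and let $\zeta$ be a smooth $\Gamma$-invariant function with $\zeta(p_\pm)=\pm1$. Then $E$ carries a $g$-anti-self-dual connection $A$ such that $|F_A|$ is $\Gamma$-invariant and $\int\zeta|F_A|^2d\mu=0$.
\end{prop}
\begin{proof}
Let $g_0$ be the round metric and $\zeta_0$ the height function. Join $(g_0,\zeta_0)$ to $(g,\zeta)$ by a straight line $(g_t,\zeta_t)$, $t\in[0,1]$.

Each element of $\Gamma$ lifts to $E$, uniquely up to gauge transformations. So $\Gamma$ acts smoothly on $\mathcal B$ and on the Hilbert bundles in which the $g_t$-self-dual curvatures take values. The fixed set in $\mathcal B$ is a closed submanifold. Let $\mathcal B_0$ be its component through the standard instanton. Over $\mathcal B_0$, the self-dual curvature lies in the $\Gamma$-invariant subbundle, and is a Fredholm section of it. Consider the family of Fredholm sections
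\[
\mathcal S_t[A]=\Bigl(F_A^{+,g_t},\ \int\zeta_t|F_A|^2_{g_t}\,d\mu_{g_t}\Bigr).
\]

Its zero set in $\mathcal B_0\times[0,1]$ is compact. Otherwise the curvature densities of a sequence of zeros would concentrate at a single point. These densities are $\Gamma$-invariant, so the point would be $p_+$ or $p_-$. The second component of $\mathcal S$ would then tend to $\pm8\pi^2$, which is impossible.

For $t=0$, the $\Gamma$-fixed points of the moduli space form the geodesic from $p_-$ to $p_+$. It is cut out transversely, because a surjective equivariant linear map is surjective on invariant vectors. Its points are the images of the standard instanton under the flow of $\nabla\zeta_0$. Along it, $\int\zeta_0|F|^2d\mu$ therefore has positive derivative, and vanishes at the center. So $\mathcal S_0$ has exactly one zero, and this zero is transverse.

Suppose that $\mathcal S_1$ had no zero. By compactness and Sard's theorem, a small finite-dimensional perturbation for $0<t<1$ would turn the zero set into a compact $1$-manifold with exactly one boundary point. This is absurd, so $\mathcal S_1$ has a zero.
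\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Give the mapping torus the metric which is locally $dt^2+g_{S^3}$, and let the length of the circle tend to infinity. These metrics converge to $\R\times S^3/\Gamma$ for every choice of base points. Lifting test functions to $\R\times S^3$ shows that this limit has Yamabe constant at least $8\sqrt6\pi/\sqrt{|\Gamma|}$. Lemma \ref{limit} gives the lower bound.

For the upper bound, we may assume that $\Gamma$ is non-trivial. By Lemma \ref{cover}, it suffices to treat the finite cover $M=(\R/\Z)\times S^3/\Gamma$. Let $g$ be a metric on it with $Y(M,g)>0$, and let $\hat g$ be the lift of $g$ to $\R\times S^3$.

For each large $n$, choose a $\Gamma$-invariant metric on $S^4$ which equals $\hat g$ on $[-n,n]\times S^3$. Fix an invariant function $\zeta$ equal to $-1$ for $t\leq-1$ and to $+1$ for $t\geq1$. Let $A_n$ be the connection provided by Proposition \ref{instanton}. Its total energy is $\int|F_{A_n}|^2d\mu=8\pi^2$. Hence there are intervals $[a,a+1]\subset[-n,-1]$ and $[b,b+1]\subset[1,n]$, with $a$ and $b$ integers, over each of which the energy is at most $8\pi^2/(n-1)$.

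Translate each of these two blocks to $[0,1]\times S^3$. We obtain anti-self-dual connections for the fixed metric $\hat g$, with energy tending to zero. The block is simply connected. So Uhlenbeck's theorem \cite[\S4.4]{dk} provides trivializations over $[\frac18,\frac78]\times S^3$ in which the connection forms tend to zero in $C^1$. Multiply these forms by a fixed function which vanishes on $[\frac13,\frac23]$ and equals $1$ outside $[\frac14,\frac34]$. This yields connections $B_n$ on $S^4$ which are trivial near the spheres $t=a+\frac12$ and $t=b+\frac12$, and for which
\begin{equation}\label{error}
\bigl\|F_{B_n}-F_{A_n}\bigr\|_2\to0 .
\end{equation}

The two spheres divide $S^4$ into two caps and a cylinder $C$. On each piece the Chern--Weil integral of $B_n$ is an integer. By (\ref{error}), it differs by $o(1)$ from the energy of $A_n$ on that piece divided by $8\pi^2$. For large $n$, one of the three integers is therefore $1$ and the others are $0$. If the integer $1$ belonged to a cap, we would have $\int\zeta|F_{A_n}|^2d\mu=\pm8\pi^2+o(1)$, contrary to the choice of $A_n$. So it belongs to $C$.

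Put $d=b-a$, and identify the two ends of $C$. We get the manifold $\hat M=(\R/d\Z)\times S^3$ with the metric $\hat g$, and on it a connection $B_n$ with $c_2=1$. Since $\hat M$ is spin and has signature zero, the twisted Dirac operator has index $-1$. The function
\[
h=4\sqrt3\,\max_{\gamma\in\Gamma}|F_{B_n}|\circ\gamma
\]
is continuous and $\Gamma$-invariant, and dominates $4|\mathcal R^-|$ by (\ref{clifford}). Because $|F_{A_n}|$ is $\Gamma$-invariant, (\ref{error}) gives
\[
\|h\|_{L^2(\hat M)}\leq4\sqrt3\sqrt{8\pi^2}+o(1)=8\sqrt6\pi+o(1).
\]
The quotient $\hat M/\Gamma$ is a $d$-fold cover of $M$. Lemmas \ref{cover} and \ref{dirac} now yield
\[
Y(M,g)\leq Y(\hat M/\Gamma,g)\leq\|h\|_{L^2(\hat M/\Gamma)}\leq\frac{8\sqrt6\pi+o(1)}{\sqrt{|\Gamma|}} .
\]
Letting $n\to\infty$ proves the upper bound.

Finally, Kato \cite{kato} showed that every Hopf surface is diffeomorphic to the mapping torus of a finite-order isometry of some $S^3/\Gamma$, with $\Gamma\subset U(2)$. The fundamental group is then an extension of $\Z$ by $\Gamma$, so $\Gamma$ is its torsion subgroup.
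\end{proof}

\section{Concluding Remarks}\label{end}

The manifolds $S^1\times S^3/\Z_m$ are Hopf surfaces. So Theorem \ref{C} shows that the positive Yamabe invariants of complex surfaces accumulate at zero, and no positive constant would serve in Theorem \ref{A} if odd $b_1$ were allowed. It also shows that the equality $Y(S^1\times S^3/\Gamma)=Y(S^4)$, quoted in the preprint version of \cite{gl}, holds only for trivial $\Gamma$.

Theorem \ref{product} has a use outside complex geometry. By \cite{adh1,adh2}, if $M'$ is obtained from a closed $4$-manifold $M$ by surgery on a circle, then $Y(M')\geq\min\{Y(M),\inf_{c\in[0,1]}Y_c\}$. The previous lower bound for this infimum was $38.9$. We now have
\[
Y(M')\geq\min\{Y(M),8\sqrt5\pi\},\qquad 8\sqrt5\pi\approx56.2 .
\]

The exact value of $Y$ for a geometrically ruled surface remains unknown. Theorem \ref{B} confines it to $[8\sqrt5\pi,8\sqrt6\pi]$. Stretching the base until it becomes flat cannot by itself reach the upper endpoint, since the computations of \cite{afp} give $Y_0<59.5$.

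For the other surfaces, Theorem \ref{B}(ii) suggests a simple answer.

\begin{conj}
Every surface obtained from a geometrically ruled surface by one or more blow-ups has $Y=12\sqrt2\pi$.
\end{conj}

We have proved the lower bound in all cases, but the upper bound only for $k=1$ and $q\geq1$. When $q=0$, the base has no non-trivial coverings, and Proposition \ref{flat} is unavailable. When $k\geq2$, a lift of $w_2$ must be odd on each of the additional exceptional spheres, and projectively flat bundles cannot cancel this contribution. The same difficulty arises for $\CP_2\#\CP_2$, whose Yamabe invariant is only known to lie between $12\sqrt2\pi$ and $8\sqrt5\pi$ \cite{gl}.

\end{document}
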